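\documentclass{amsart}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\N}{\mathbb{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\Norm}[1]{\Bigl\|#1\Bigr\|}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Pel}{Pe\l\-czy\'nski}

\begin{document}
\title{The Grothendieck property for noncommutative $H^\infty$ and nest algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that maximal subdiagonal algebras in $\sigma$-finite von Neumann algebras, as well as all nest algebras,
have \Pel's property (V) and are Grothendieck spaces. This contains both Bourgain's theorem on $H^\infty$ and
Pfitzner's theorem on von Neumann algebras.
\end{abstract}
\subjclass[2020]{46B20, 46L52, 47L35}
\keywords{Grothendieck space, property (V), Phillips' lemma, subdiagonal algebra, nest algebra}

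\maketitle\noindent
A classical consequence of Phillips' lemma \cite{Phillips} is that $l^\infty$ is a Grothendieck space: weak$^*$-null
sequences in its dual are weakly null (see \cite[Ch.\ VII]{Die}). This has been extended in two directions.
Bourgain \cite{Bou} replaced $l^\infty$ by the algebra $H^\infty$ of the disc, and Pfitzner \cite{Pf94} replaced it by an
arbitrary von Neumann algebra. Both obtained the stronger property (V). Arveson's subdiagonal algebras \cite{Arv},
the noncommutative $H^\infty$-spaces, include the algebras of both theorems, so the question arises whether they
are all Grothendieck spaces. The answer is yes (the terminology is recalled below):

\begin{thm}\label{main}
Let $A$ be a maximal subdiagonal algebra in a $\sigma$-finite von Neumann algebra, or a nest subalgebra of an arbitrary
von Neumann algebra. Then $A$ has property {\rm(V)} and is a Grothendieck space, and every operator on $A$ that is not
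weakly compact is an isomorphism on a copy of $l^\infty$. All ultrapowers and all duals of even order of $A$ also have
property {\rm(V)} and are Grothendieck spaces.
\end{thm}

\noindent Its proof closes the note.\smallskip

Besides the cases just mentioned, the theorem covers the upper triangular operators on $l^2$, the Volterra nest
algebra, and the bounded analytic functions on the disc with values in $B(l^2)$. To our knowledge the question was
open for each of these; see \cite{GK} for a survey of Grothendieck spaces. The closest earlier results concern the predual.
Ueda \cite{Ueda} showed that the predual of a finite subdiagonal algebra $A$ is L-embedded and has property (V$^*$);
see \cite{BL} for the $\sigma$-finite case. Pfitzner's version of Phillips' lemma for L-embedded spaces \cite{Pf10}
then shows that the normal parts of a weak$^*$-null sequence in $A^*$ are weakly null. What remained were the singular parts.
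L-embeddedness alone cannot control them: the space $(\bigoplus l^\infty_n)_{l^1}$ is L-embedded, while its dual contains
a complemented copy of $l^1$ \cite{Joh}.\medskip

\noindent{\em Preliminaries.}
Scalars are complex and $B_X$ is the closed unit ball of $X$. A series $\sum u_k$ in $X$ is {\em wuC} if the sums
$\sum_{k\le n}\alpha_ku_k$ with $|\alpha_k|\le1$ are uniformly bounded. Its terms are then weakly null, and if $X$ is a dual
space then $\sum\alpha_ku_k$ is weak$^*$-convergent for every $(\alpha_k)\in l^\infty$.
The space $X$ has {\em property} (V) \cite{Pel} if for each bounded $K\subset X^*$ that is not relatively weakly compact
there is a wuC-series $\sum u_k$ in $X$ with $\inf_k\sup_{\varphi\in K}|\varphi(u_k)|>0$. Property (V) and the Grothendieck
property pass to quotients. Phillips' lemma says that if $(\mu_n)$ is a sequence of bounded finitely additive measures
on $\N$ with $\mu_n(E)\to0$ for all $E\subset\N$, then $\sum_k|\mu_n(\{k\})|\to0$.

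Let $M$ be a von Neumann algebra and $A\subset M$ a weak$^*$-closed unital subalgebra. We write $\re x=(x+x^*)/2$ and
$\im x=(x-x^*)/2i$. The algebra $A$ is {\em subdiagonal} with respect to a faithful normal conditional expectation
$\Phi$ from $M$ onto $\{x\in A: x^*\in A\}$ if $\Phi$ is multiplicative on $A$ and $\{x+y^*:x,y\in A\}$ is weak$^*$-dense in $M$.
It is {\em maximal} if no larger algebra is subdiagonal with respect to $\Phi$. It is {\em finite} if
$\tau\circ\Phi=\tau$ for some faithful normal tracial state $\tau$ on $M$, and in this case it is maximal \cite{Exel}.
A {\em nest subalgebra} of $M$ is an algebra $\{x\in M: xp=pxp \mbox{ for all } p\in\mathcal N\}$, where $\mathcal N$ is a
totally ordered set of projections of $M$. For $M=B(H)$ these are the nest algebras.

In the finite case let $H^p$ and $H^p_0$ be the closures of $A$ and of $A\cap\ker\Phi$ in $L^p=L^p(M,\tau)$.
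Products of unbounded operators are taken in the $*$-algebra of operators affiliated with $M$.
We need three standard facts, the second of which is the noncommutative M.~Riesz theorem
(\cite{MW}, \cite{Ran}, \cite[\S8]{PX}).
\begin{itemize}
\item[(H1)] There is a real-linear contraction $u\mapsto\tilde u$ on the self-adjoint part of $L^2$ such that
$u+i\tilde u\in H^2$.
\item[(H2)] Every $x\in L^4$ can be written as $x=x_++x_-$ with $x_+\in H^4$ and $x_-^*\in H^4_0$.
\item[(H3)] $H^4\cap M=A$.
\end{itemize}

The scheme of the proof is taken from \cite{Pf10}. One grows a wuC-series by splitting a remainder, again and again, into
two almost M-orthogonal pieces, so that the losses $1+\eps_k$ have a convergent product. Then one applies Phillips' lemma
to the measures induced by the series. In \cite{Pf10} the splitting comes from the L-projection and local reflexivity.
Here it comes from maps $y\mapsto zyz$ with suitable $z\in B_A$, which can also separate singular functionals from one another.

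The elements $z$ are provided by the following property, which is modelled on the analytic partitions of unity of
\cite{Bou}. We say that a weak$^*$-closed unital subalgebra $A$ of $M$ {\em has cut-offs} if the following holds for every
$0<\eps<1$, with $\eta=10^{-24}\eps^{12}$. Whenever $h_1,\dots,h_n\in M$ and $t_1,\dots,t_n\ge0$ satisfy
\begin{equation}\label{hyp}
0\le h_j\le1,\qquad \sum_j t_j=1,\qquad \sum_j t_jh_j\le\eta,
\end{equation}
there are $z_1,\dots,z_n\in B_A$ such that
\begin{gather}
\norm{h_j^{1/2}z_j}\le\eps\quad\mbox{and}\quad\norm{z_jh_j^{1/2}}\le\eps\quad\mbox{for all } j,\label{cut1}\\
\sum_j t_j\re(1-z_j)\le\eps.\label{cut2}
\end{gather}
It matters that \eqref{cut2} is an operator inequality, because it can then be tested on singular states.

On the circle, cut-offs can be built from quotients of two analytic functions whose imaginary parts are dominated by their
real parts. This device, and the iteration in Lemma~\ref{major} that produces such functions, are familiar from
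Kislyakov's work (see \cite{Kis}). In the noncommutative case such a quotient gives no control of the operator norm.
The new point, in Lemma~\ref{cutoff}, is to use instead the geometric mean of one operator and the inverse of the other.
For accretive operators this mean and its integral formula go back to Drury \cite{Dru}; see also \cite{LS}.
We prove what we need of it.

Let $\cS$ be the set of those $a\in A$ for which $\re a$ is positive and invertible and $\pm\im a\le2\re a$.
It is stable under sums and under multiplication by positive numbers.

\begin{lem}\label{major}
Let $A$ be a finite subdiagonal algebra in $M$.
\begin{itemize}
\item[(a)] If $a\in\cS$ then $a^{-1}\in\cS$, $\norm{a^{-1}}\le\norm{(\re a)^{-1}}$, and
\begin{equation}\label{inv}
\tfrac15(\re a)^{-1}\le\re(a^{-1})\le(\re a)^{-1}.
\end{equation}
\item[(b)] For every positive invertible $u\in M$ there is $a\in\cS$ with $\re a\ge u$ and $\norm{\re a}_2\le100\norm{u}_2$.
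\end{itemize}
\end{lem}

\begin{proof}
(a) With $v=\re a$ we can write $a=v^{1/2}(1+is)v^{1/2}$, where $s=s^*$ and $\norm{s}\le2$. Hence
\begin{equation}\label{formula}
a^{-1}=v^{-1/2}(1-is)(1+s^2)^{-1}v^{-1/2}.
\end{equation}
This gives the norm estimate, \eqref{inv}, and $\pm\im(a^{-1})\le2\re(a^{-1})$. For small $t>0$ we have $\norm{1-ta}<1$,
so $a^{-1}\in A$ by the Neumann series.

(b) Put $u_0=u$, $u_{n+1}=|\tilde u_n|$ and $v=\sum_{n\ge0}2^{-n}u_n\in L^2$. By (H1),
\[
v\ge u,\qquad\norm{v}_2\le2\norm{u}_2,\qquad\pm\tilde v\le\sum_{n\ge0}2^{-n}u_{n+1}\le2v,
\]
and $f=v+i\tilde v$ lies in $H^2$. The operator $v^{-1}$ is bounded, with $v^{-1}\le u^{-1}$, and
$s=v^{-1/2}\tilde vv^{-1/2}$ is a self-adjoint element of $M$ of norm at most $2$. So the right-hand side of \eqref{formula}
defines an element $b\in M$ with
\[
fb=1,\qquad\pm\im b\le2\re b,\qquad\tfrac15v^{-1}\le\re b\le v^{-1}.
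\]

We check that $b\in A$. Write $b=b_++b_-$ as in (H2). Then $fb_-=1-fb_+\in H^{4/3}$ and $b_-^*\in H^4_0$, so that
$\tau(b_-^*fb_-)=0$. Taking real parts we get $\tau(b_-^*vb_-)=0$. Since $v\ge u$ and $u$ is invertible, $b_-=0$.
Thus $b\in A$ by (H3).

Let $N=\norm{u}$. Then $b+1/N\in\cS$ and
\[
\tfrac15(v^{-1}+1/N)\le\re(b+1/N)\le u^{-1}+1/N\le2u^{-1}.
\]
By (a), the element $a=10(b+1/N)^{-1}$ lies in $\cS$ and satisfies
$u\le\re a\le50(v^{-1}+1/N)^{-1}\le50v$. Therefore $\norm{\re a}_2\le100\norm{u}_2$.
\end{proof}

\begin{lem}\label{cutoff}
Every finite subdiagonal algebra has cut-offs.
\end{lem}

\begin{proof}
Assume \eqref{hyp}. The $n$-tuples in $B_A$ that satisfy \eqref{cut1} form a non-empty weak$^*$-compact convex set.
So do the corresponding sums $\sum t_j\re(1-z_j)$. Suppose that none of these sums belongs to the weak$^*$-closed convex set
$\{y\in M:y=y^*\le\eps\}$. Then the two sets are strictly separated by a normal hermitian functional $\omega$, which must be
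positive and may be taken to be a state. The minimum of $\omega$ on the first set is then larger than $\eps$.
After a small perturbation we may assume that $\omega=\tau(u^2\,\cdot\,)$, where $u\in M$ is positive and invertible and
$\norm{u}_2=1$. It is therefore enough to construct, for such an $\omega$, elements $z_j\in B_A$ satisfying \eqref{cut1} and
\begin{equation}\label{goal}
\sum_jt_j\,\omega(\re(1-z_j))\le\eps.
\end{equation}

By Lemma~\ref{major}(b) there is $a\in\cS$ such that $w=\re a$ satisfies $w\ge u$ and $\norm{w}_2\le100$.
By the same lemma there are $b_j\in\cS$ such that $g_j=\re b_j$ satisfies
\[
g_j\ge h_jwh_j+\sqrt\eta,\qquad\norm{g_j}_2\le100\,(\norm{h_jwh_j}_2+\sqrt\eta).
\]
We have $\norm{h_jwh_j}_2^2\le\tau(w^2h_j^2)\le\tau(w^2h_j)$. So \eqref{hyp} and the Cauchy--Schwarz inequality give
$\sum t_j\norm{h_jwh_j}_2\le\sqrt\eta\,\norm{w}_2$, and hence
\begin{equation}\label{gsmall}
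\sum_jt_j\norm{g_j}_2\le10100\sqrt\eta.
\end{equation}

Define
\[
c_j=\frac2\pi\int_0^\infty(r^2a+b_j^{-1})^{-1}\,dr,\qquad
m_j=\frac2\pi\int_0^\infty(r^2w+g_j^{-1})^{-1}\,dr.
\]
By Lemma~\ref{major}(a) the element $r^2a+b_j^{-1}$ lies in $\cS$, and its real part lies between
$\frac15(r^2w+g_j^{-1})$ and $r^2w+g_j^{-1}$. A second application of Lemma~\ref{major}(a) shows that the integrals converge in
norm and that
\begin{equation}\label{mean}
c_j\in\cS,\qquad\tfrac15m_j\le\re c_j\le5m_j.
\end{equation}
Since $r^2w+g_j^{-1}=w^{1/2}\bigl(r^2+(w^{1/2}g_jw^{1/2})^{-1}\bigr)w^{1/2}$, the functional calculus yields
\[
m_j=w^{-1/2}(w^{1/2}g_jw^{1/2})^{1/2}w^{-1/2}.
\]
Now $w^{1/2}g_jw^{1/2}\ge(w^{1/2}h_jw^{1/2})^2$ and the square root is operator monotone. Thus
\begin{equation}\label{riccati}
m_j\ge h_j\qquad\mbox{and}\qquad m_jwm_j=g_j.
\end{equation}
Using $\norm{u}_2=1$ and $u\le w$ we obtain
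\[
\omega(m_j)^2=\tau(u\cdot u^{1/2}m_ju^{1/2})^2\le\tau(m_jum_ju)\le\tau(m_jwm_jw)=\tau(g_jw)\le100\norm{g_j}_2.
\]
Together with \eqref{gsmall} this gives
\begin{equation}\label{msmall}
\sum_jt_j\,\omega(m_j)\le2000\,\eta^{1/4}.
\end{equation}

Finally put $\lambda=5/\eps^2$ and $z_j=(1+\lambda c_j)^{-1}$. By Lemma~\ref{major}(a), $z_j\in B_A$. Moreover
\[
z_j^*(1+\lambda\re c_j)z_j=z_j(1+\lambda\re c_j)z_j^*=\re z_j\le1,
\]
and $\lambda\re c_j\ge\eps^{-2}h_j$ by \eqref{mean} and \eqref{riccati}. This proves \eqref{cut1}.
On the other hand $1-z_j=(1+(\lambda c_j)^{-1})^{-1}$, so \eqref{inv} and \eqref{mean} show that
\[
\re(1-z_j)\le\bigl(\re((\lambda c_j)^{-1})\bigr)^{-1}\le5\lambda\re c_j\le125\,\eps^{-2}m_j.
\]
By \eqref{msmall} the left-hand side of \eqref{goal} is at most $250000\,\eps^{-2}\eta^{1/4}=\eps/4$.
\end{proof}

\begin{cor}\label{all}
Every algebra $A$ as in Theorem~\ref{main} has cut-offs. So does the subalgebra $l^\infty(I,A)$ of $l^\infty(I,M)$,
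for every set $I$.
\end{cor}

\begin{proof}
Let $h_j$ and $t_j$ satisfy \eqref{hyp}. Suppose first that $M$ is $\sigma$-finite and $A$ is maximal subdiagonal.
Then $A$ is invariant under the modular group of every faithful normal state preserved by $\Phi$ \cite{JOS}.
So we can use Haagerup's reduction theorem \cite{HJX} in the form given by Xu \cite[\S\S2--3]{Xu}. It provides
a von Neumann algebra $R\supset M$, a normal conditional expectation $E:R\to M$, a weak$^*$-closed subalgebra
$\widehat A\subset R$ with $E(\widehat A)=A$, and normal conditional expectations $E_l$ ($l\in\N$) from $R$ onto
von Neumann subalgebras $R_l$, with the following two properties: $E_l(x)\to x$ $\sigma$-strongly for all $x\in R$, and
$\widehat A\cap R_l$ is a finite subdiagonal algebra in $R_l$.

The elements $E_l(h_j)$ satisfy \eqref{hyp}, so Lemma~\ref{cutoff} gives corresponding contractions
$z_{j,l}\in\widehat A\cap R_l$. Let $\hat z_j\in\widehat A$ be the weak$^*$-limit of $(z_{j,l})_l$ along a free ultrafilter.
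Since $E_l(h_j)^{1/2}\to h_j^{1/2}$ strongly, the products $E_l(h_j)^{1/2}z_{j,l}$ and $z_{j,l}E_l(h_j)^{1/2}$ tend weak$^*$
along the ultrafilter to $h_j^{1/2}\hat z_j$ and $\hat z_jh_j^{1/2}$. Hence the $\hat z_j$ satisfy \eqref{cut1} and \eqref{cut2}.
So do the elements $z_j=E(\hat z_j)\in B_A$, because $E$ is a unital positive contraction and an $M$-bimodule map.

Next let $A$ be the nest subalgebra given by finitely many projections $0=p_0\le\dots\le p_d=1$, and put $q_k=p_k-p_{k-1}$.
Then $A$ is subdiagonal with respect to $\Phi(x)=\sum q_kxq_k$. It is also maximal. Indeed, if $x$ belongs to a larger
subdiagonal algebra and $y=q_kxq_l$ with $k>l$, then $y^*\in A$ and $\Phi(y^*y)=\Phi(y^*)\Phi(y)=0$, so $y=0$.
Thus $A$ has cut-offs if $M$ is $\sigma$-finite. For general $M$, the $\sigma$-finite projections $e$ that commute with all $q_k$
form a net increasing to $1$. The case just treated, applied in $eMe$ to the elements $eh_je$, gives contractions in
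$eAe\subset A$ that satisfy \eqref{cut1}, and \eqref{cut2} with $e$ in place of $1$. A weak$^*$-cluster point of these
$n$-tuples satisfies \eqref{cut1} and \eqref{cut2}.

For an arbitrary nest $\mathcal N$, consider for each finite $\mathcal F\subset\mathcal N$ the $n$-tuples of contractions in the
nest subalgebra of $\mathcal F$ that satisfy \eqref{cut1} and \eqref{cut2}. These sets are non-empty and weak$^*$-compact, and they
decrease as $\mathcal F$ increases. Any point of their intersection will do.

The statement on $l^\infty(I,A)$ follows by choosing the $z_j$ coordinate by coordinate.
\end{proof}

It remains to turn cut-offs into a wuC-series.

\begin{lem}\label{series}
Suppose that $A\subset M$ has cut-offs and that $K\subset B_{A^*}$ is not relatively weakly compact. Then there are $\delta>0$,
a wuC-series $\sum u_k$ in $A$ and functionals $\varphi_k\in K$ such that $|\varphi_k(u_k)|>\delta$ for all $k$.
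\end{lem}

\begin{proof}
Write $\sigma(x)=(x^*x+xx^*)/2$. In the spirit of the weak compactness criteria of Akemann \cite{Ake} and
Jarchow \cite{Jar} we put, for $L\subset B_{A^*}$,
\[
\gamma(L)=\inf_{\omega,\,\rho}\ \sup\{|\varphi(x)|:\ \varphi\in L,\ x\in B_A,\ \omega(\sigma(x))\le\rho\}.
\]
Here $\omega$ runs through all states of $M$, normal or not, $\rho$ runs through the positive numbers, and $\gamma(\emptyset)=0$.
We record four properties of $\gamma$.
\begin{itemize}
\item[(i)] $\gamma(L_1\cup L_2)=\max(\gamma(L_1),\gamma(L_2))$.
\item[(ii)] If each point of $L$ is at distance at most $\theta$ from $L'$, then $\gamma(L)\le\gamma(L')+\theta$.
\item[(iii)] If $\gamma(L)=0$, then $L$ is relatively weakly compact.
\item[(iv)] If $\gamma(L)>\delta>0$ and $\eta>0$, then there are finitely many $y_j\in B_A$ and $t_j\ge0$ with
$\sup_{\varphi\in L}|\varphi(y_j)|>\delta$, $\sum t_j=1$ and $\sum t_j\sigma(y_j)\le\eta$.
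\end{itemize}
Property (i) follows by averaging two states, and (ii) is clear.

For (iii) let $\theta>0$. There are $\omega$ and $\rho$ such that
$|\varphi(x)|\le\theta\norm{x}+\theta\rho^{-1/2}\omega(\sigma(x))^{1/2}$ for all $\varphi\in L$ and $x\in A$.
By the Hahn--Banach theorem $L\subset\theta B_{A^*}+W$, where $W$ is the set of functionals dominated by the second summand.
That summand is a continuous Hilbertian seminorm, so $W$ is weakly compact. As $\theta$ is arbitrary, Grothendieck's
lemma \cite[Ch.\ XIII]{Die} gives (iii).

If (iv) fails, then the convex hull of $\{\sigma(y):y\in B_A,\ \sup_{\varphi\in L}|\varphi(y)|>\delta\}$ misses the open convex set
of self-adjoint elements with spectrum in $(-\infty,\eta)$. A separating functional is positive, and we normalize it to a
state $\omega$. Then $\omega(\sigma(y))\ge\eta$ for all these $y$. Taking $\rho=\eta/2$ we get $\gamma(L)\le\delta$, a contradiction.

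\smallskip
{\em Claim. If $\gamma(L)>\delta>0$ and $\theta>0$, then there are $x\in B_A$ and a linear contraction $T:A\to A$ such that
$\sup_{\varphi\in L}|\varphi(x)|>\delta$, $\gamma(T^*L)>\delta$, and}
\begin{equation}\label{split}
\norm{\alpha x+Ty}\le(1+\theta)\max(|\alpha|,\norm{y})\qquad\mbox{for all }\alpha\in\mathbb C,\ y\in A.
\end{equation}

Choose $0<\eps<1$ with $3\eps\le\theta$ and $\sqrt{8\eps}<\gamma(L)-\delta$. Take $y_j$ and $t_j$ as in (iv) with
$\eta=10^{-24}\eps^{12}$. Let $z_j\in B_A$ satisfy \eqref{cut1} and \eqref{cut2} for $h_j=\sigma(y_j)$, and define $T_jy=z_jyz_j$.

We first show that every pair $(y_j,T_j)$ satisfies \eqref{split}. Let $|\alpha|\le1$ and $y\in B_A$, and put $p=\alpha y_j$ and
$q=z_jyz_j$. Both $pp^*$ and $p^*p$ are at most $2h_j$. So \eqref{cut1} shows that $\norm{z_j^*p}$ and $\norm{pz_j^*}$ are at most
$\sqrt2\,\eps$, and then so are $\norm{q^*p}$ and $\norm{pq^*}$. Therefore
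\begin{align*}
\norm{p+q}^2&\le\norm{p^*p+q^*q}+2\sqrt2\,\eps
=\Norm{\begin{pmatrix}pp^*&pq^*\\ qp^*&qq^*\end{pmatrix}}+2\sqrt2\,\eps\\
&\le1+3\sqrt2\,\eps\le(1+\theta)^2.
\end{align*}

Now let $\varphi\in L$. By the Hahn--Banach theorem and the GNS construction, $\varphi(y)=\langle\pi(y)\xi,\zeta\rangle$ for
a unital $*$-representation $\pi$ of $M$ and vectors $\xi,\zeta$ of norm at most one. The identity
$y-z_jyz_j=y(1-z_j)+(1-z_j)yz_j$ gives
\[
\norm{\varphi-T_j^*\varphi}\le\norm{\pi(1-z_j)\xi}+\norm{\pi(1-z_j^*)\zeta}.
\]
For a contraction $z$, both $(1-z)^*(1-z)$ and $(1-z)(1-z)^*$ are at most $2\re(1-z)$. Hence \eqref{cut2} implies
\[
\sum_jt_j\norm{\varphi-T_j^*\varphi}^2\le8\eps .
\]
So $L$ is the union of the finitely many sets $L_j=\{\varphi\in L:\norm{\varphi-T_j^*\varphi}\le\sqrt{8\eps}\}$.
By (i) there is $j$ with $\gamma(L_j)=\gamma(L)$. By (ii), $\gamma(T_j^*L)\ge\gamma(L)-\sqrt{8\eps}>\delta$.
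The claim holds with $x=y_j$ and $T=T_j$.

\smallskip
By (iii) we can fix $\delta$ with $0<\delta<\gamma(K)$. Let $\eps_k>0$ be such that $\prod(1+\eps_k)\le2$.
Starting from $K_1=K$, apply the claim to $L=K_k$ and $\theta=\eps_k$. This gives an element $x_k$ and a contraction $V_k$.
The set $K_{k+1}=V_k^*K_k$ again satisfies $\gamma(K_{k+1})>\delta$, so the process continues. Put
\[
u_1=x_1,\qquad u_k=V_1\cdots V_{k-1}x_k\quad(k\ge2).
\]
Since $K_k=\{\varphi\circ V_1\cdots V_{k-1}:\varphi\in K\}$, there is $\varphi_k\in K$ with $|\varphi_k(u_k)|>\delta$.
Furthermore, for all scalars $\alpha_j$ and all $y\in A$,
\begin{equation}\label{wuc}
\Norm{\sum_{j=1}^k\alpha_ju_j+V_1\cdots V_ky}\le\Bigl(\prod_{j=1}^k(1+\eps_j)\Bigr)\max(|\alpha_1|,\dots,|\alpha_k|,\norm{y}).
\end{equation}
For $k=1$ this is \eqref{split}. To pass from $k$ to $k+1$, apply \eqref{wuc} with $\alpha_{k+1}x_{k+1}+V_{k+1}y$ in place
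of $y$ and use \eqref{split}. Taking $y=0$ in \eqref{wuc} we see that $\sum u_k$ is wuC.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $X$ be $A$ or $l^\infty(I,A)$. By Corollary~\ref{all} and Lemma~\ref{series}, $X$ has property (V).
It is a dual space, being weak$^*$-closed in a von Neumann algebra.

Suppose that $(\psi_n)$ is a weak$^*$-null sequence in $B_{X^*}$ that is not weakly null. Then $\{\psi_n:n\in\N\}$ is not
relatively weakly compact. Lemma~\ref{series} gives $\delta>0$, a wuC-series $\sum u_k$ and indices $n_k$ with
$|\psi_{n_k}(u_k)|>\delta$. As $(u_k)$ is weakly null, $n_k\to\infty$. The formula
\[
\mu_n(E)=\psi_n\Bigl(\sum_{k\in E}u_k\Bigr),\qquad E\subset\N,
\]
with the sum taken in the weak$^*$-topology of $X$, defines bounded finitely additive measures such that $\mu_n(E)\to0$ for
every $E$. Phillips' lemma now yields
\[
\delta<|\psi_{n_k}(u_k)|\le\sum_l|\mu_{n_k}(\{l\})|\longrightarrow0,
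\]
which is absurd. So $X$ is a Grothendieck space.

Let $T:A\to Y$ be a contraction that is not weakly compact. Lemma~\ref{series}, applied to $K=T^*(B_{Y^*})$, gives a
wuC-series $\sum u_k$ with $\inf\norm{Tu_k}>0$. Define $U:l^\infty\to A$ by the weak$^*$-sums $U(\alpha_k)=\sum\alpha_ku_k$.
By Rosenthal's theorem \cite{Ros}, an operator on $l^\infty$ that is bounded away from zero on the unit vectors is an
isomorphism on $l^\infty(E)$ for some infinite $E\subset\N$. Applying this to $TU$ we find that $T$ is an isomorphism on
$U(l^\infty(E))$, which is a copy of $l^\infty$.

Finally, every ultrapower of $A$ is a quotient of some $l^\infty(I,A)$. For any Banach space $Z$, Goldstine's theorem shows that
the weak$^*$-limit along a suitable ultrafilter on a suitable set $J$ maps $l^\infty(J,Z)$ onto $Z^{**}$.
If $Z$ is a quotient of $l^\infty(I,A)$, then $l^\infty(J,Z)$, and hence $Z^{**}$, is a quotient of $l^\infty(J\times I,A)$.
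By induction every dual of even order of $A$ is a quotient of a space of this form. All these quotients inherit property (V)
and the Grothendieck property.
\end{proof}

\end{document}
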